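\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,textwidth=158mm,textheight=235mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\paragraph}[1]{\par\medskip\noindent{\itshape #1}\enspace\ignorespaces}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\title[Stability of the supersonic blow-up rate]{Stability of the supersonic blow-up rate for the three-dimensional radial Zakharov system}
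\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Zakharov's supersonic collapse law, with length scale
$(T-t)^{2/3}$, holds on open sets of smooth radial data for the
three-dimensional Zakharov system. These sets contain data of every
positive mass. In particular, the blow-up rate of Yin's asymptotically
self-similar solution with the first profile persists under all small
radial perturbations in $H^{12}\times H^{11}\times H^{10}$. We project
the field onto the ground state of the density-dependent Schr\"odinger
operator and cancel the fast coupling with a corrected mass. The
remaining slow dynamics preserves a cone of densities whose ball
averages are concave in $|x|^2$. This cone gives two-sided bounds on
the collapse speed without linearization at a profile.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and supersonic collapse}

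This paper concerns the scalar Zakharov system
\begin{equation}\label{eq:Z}
 \begin{cases}
 \ii\partial_t\psi+\Delta\psi=n\psi,\\
 \partial_t^2n-\Delta n=\Delta|\psi|^2,
 \end{cases}
 \qquad (t,x)\in[0,T)\times\R^3 .
\end{equation}
The complex field $\psi$ is the envelope of a Langmuir wave, and the
real field $n$ is the fluctuation of the ion density. The wave is
trapped where $n$ is negative. Its intensity expels ions from that
region and deepens the trap. Zakharov \cite{Zakharov} predicted that
this process ends in a singularity. The flow preserves $\norm\psi_2$
and, when $\partial_tn\in\dot H^{-1}$, the Hamiltonian
\begin{equation}\label{eq:ham}
 \norm{\nabla\psi}_2^2+\int n|\psi|^2+\tfrac12\norm n_2^2
 +\tfrac12\norm{\partial_tn}_{\dot H^{-1}}^2 .
\end{equation}

We take $(\psi,n,\partial_tn)$ in the space $\X$ of radial elements of
$H^{12}\times H^{11}\times H^{10}$. By
\cite[Proposition~1.1]{GTV}, each datum in $\X$ has a unique maximal
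solution, continuous in time with values in $\X$. The solution depends
continuously on the datum, and its lifespan is bounded below on
bounded sets.

\paragraph{The supersonic law.}
The formal theory \cite{Zakharov,BZS,ZS} predicts a collapse of the form
\begin{equation}\label{eq:law}
 |\psi|\approx\frac1{T-t}P\Bigl(\frac x{\ell_*}\Bigr),\qquad
 n\approx\frac1{\ell_*^2}N\Bigl(\frac x{\ell_*}\Bigr),\qquad
 \ell_*=\sqrt3\,(T-t)^{2/3},
\end{equation}
where the radial profiles solve
\begin{equation}\label{eq:profile}
 \Delta P-P-NP=0,\qquad
 \tfrac49(r\partial_r+2)(r\partial_r+\tfrac72)N=\Delta P^2 .
\end{equation}
Masselin \cite{Masselin} constructed a sequence of solutions of
\eqref{eq:profile}. Landman, Papanicolaou, Sulem, Sulem and Wang
\cite{LPSSW} observed numerically that a large class of data follows
\eqref{eq:law} with the first of these profiles. Cher, Czubak and
Sulem \cite[Remark~2.3]{CCS} recorded that no stability result was
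known for this regime, even for well-prepared radial data.

\paragraph{Rigorous blow-up results.}
Merle \cite{Merle} showed that radial solutions of negative energy
blow up in finite or infinite time. Liu \cite{Liu} recently excluded
the second alternative. These virial arguments do not determine the
rate. Lower bounds for the growth of Sobolev norms are proved in
\cite{CoCS}. Yin \cite{Yin} constructed, for each of Masselin's
profiles, a smooth solution satisfying \eqref{eq:law}. His
construction integrates backward from the singular time, and he leaves
stability open in \cite[Remark~1.3]{Yin}. To our knowledge, the law
$(T-t)^{2/3}$ has been proved only for such specially constructed
solutions. Theorem~\ref{thm:main} proves it on open sets of radial data.

\paragraph{The two-dimensional theory and the two time scales.}
In dimension two, Ghoul, Liu and Masmoudi \cite{GLM} proved asymptotic
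stability of the small-parameter self-similar solutions of Glangetas
and Merle \cite{GM}. We take our treatment of the Schr\"odinger
equation from their work. They make the error orthogonal to the ground
state of the operator with the \emph{full} density. They then remove
the response to the density before differentiating its mass, so that
only terms on the slow time scale remain. The underlying integration
by parts is that of Kato's adiabatic theorem \cite{Kato}. It appears
for the Landau--Pekar equations in \cite{FG,LRSS}, and a related
separation of time scales is used in \cite{KS}.

The slow dynamics in \cite{GLM} is controlled by a coercive energy
near the NLS ground state. The system \eqref{eq:profile} has no small
parameter, and no such coercivity is known for it. We use an invariant
cone in its place. Convexity in $r^2$ is a classical tool for radial
bound states \cite{BGM}, and it also enters
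\cite[Appendix~B]{GLM}. What is new here is its propagation in time
and the bounds on the collapse speed that follow from it.

\subsection{Cavities and main theorem}

For a real continuous potential $V$ vanishing at infinity, let $-E(V)$
be the bottom of the spectrum of $-\Delta+V$. If $E(V)>0$, this is a
simple eigenvalue. We write $\phi(V)$ for its positive eigenfunction
with $\norm{\phi(V)}_2=1$.

\begin{definition}
A real radial function $V\in H^6(\R^3)$ is a \emph{cavity} if its mean
value over the ball $\{|x|<r\}$ is a concave function of $r^2$.
\end{definition}

\begin{theorem}[Open sets of supersonic collapse]\label{thm:main}
Let $M>0$, and let $U,W\in H^{11}$ be nonzero cavities with $E(U)>0$.
There are $\delta_*>0$ and $C\ge1$, depending only on $(M,U,W)$, with
the following property. Let $0<\lambda_0<\delta_*$, and let
$(\psi_{\rm in},n_{\rm in},\dot n_{\rm in})\in\X$ satisfy
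\begin{equation}\label{eq:data}
\begin{aligned}
 \delta:={}&\norm{\lambda_0^{3/2}\psi_{\rm in}(\lambda_0\cdot)-\sqrt M\phi(U)}_{H^{12}}
 +\norm{\lambda_0^{2}n_{\rm in}(\lambda_0\cdot)-U}_{H^{11}}\\
 &+\norm{\lambda_0^{7/2}\dot n_{\rm in}(\lambda_0\cdot)-W}_{H^{10}}<\delta_* .
\end{aligned}
\end{equation}
Then the solution of \eqref{eq:Z} with these data blows up at a time
$T\le C\lambda_0^{3/2}$. For $0\le t<T$, with $\ell=(T-t)^{2/3}$, the
following statements hold.

\textup{(i) Blow-up rates.} Each of the quantities
\[
 \ell\norm{\nabla\psi(t)}_2,\qquad \ell^{3/2}|\psi(t,0)|,\qquad
 \ell^{1/2}\norm{n(t)}_2,\qquad -\ell^2n(t,0),\qquad \ell^2E(n(t))
\]
lies in $[C^{-1},C]$.

\textup{(ii) Bounds in self-similar variables.}
\[
 \norm{\ell^{3/2}\psi(t,\ell\,\cdot)}_{H^{12}}
 +\norm{\ell^{2}n(t,\ell\,\cdot)}_{H^{10}}
 +\norm{\ell^{7/2}\partial_tn(t,\ell\,\cdot)}_{H^{10}}\le C .
\]

\textup{(iii) Concentration of mass.} Write $\psi=a(t)\phi(n)+z$ with
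$z\perp\phi(n)$. There is $M_\infty$ such that
\[
 \norm{z(t)}_2+|M_\infty-M|\le C(\delta+\lambda_0^{1/2}),\qquad
 \bigl||a(t)|^2-M_\infty\bigr|\le C(T-t)^{1/3}.
\]
Moreover $\norm{\phi(n(t))}_{L^2(|x|>L\ell)}\le C/L$ for every $L\ge1$.
\end{theorem}

Condition \eqref{eq:data} defines an open subset of $\X$. The first
self-similar profile gives an admissible pair $(U,W)$, which leads to
the next statement.

\begin{corollary}[Stability of the self-similar rate]\label{cor:yin}
Let $(\psi_*,n_*)$ be the solution of \cite[Theorem~1.1]{Yin} with the
first profile, and let $T_*$ be its blow-up time. There is a
neighborhood of its initial datum in $\X$ on which every solution
blows up at a finite time $T$ and satisfies \textup{(i)} and
\textup{(ii)} for $t$ close to $T$. The time $T$ tends to $T_*$ as the
datum tends to that of $(\psi_*,n_*)$.
\end{corollary}

\begin{remark}[Scope]
These results settle the stability of the collapse law in the smooth
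radial class. We do not prove that the rescaled solution converges to
$(P,N)$ or stays close to it, and we do not treat nonradial
perturbations. Those parts of the question in \cite{CCS,Yin} are not
answered here. The Sobolev indices have not been optimized.
\end{remark}

\begin{remark}[Explicit data]
For any $M>0$ and $\kappa>0$ one may take $U=-10\e^{-|x|^2}$ and
$W=\kappa\Delta\e^{-|x|^2}$. The test function $\e^{-|x|^2/2}$ shows
that $E(U)>0$. For $\delta=0$ the Hamiltonian \eqref{eq:ham} equals
$\lambda_0^{-2}\bigl(\frac12\norm W_{\dot H^{-1}}^2-ME(U)+O(\lambda_0)\bigr)$.
The open sets therefore contain finite-energy data of either sign of
energy.
\end{remark}

\subsection{Outline of the proof}
\leavevmode\par

\paragraph{The two time scales.}
At length $\lambda$, the field oscillates on the time scale
$\lambda^2$ and the density changes on the time scale $\lambda^{3/2}$.
Sound needs the longer time $\lambda$ to cross the core. To leading
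order the field is thus a multiple of $\phi(n)$, and
\begin{equation}\label{eq:slow}
 \partial_t^2n=M\Delta\bigl(\phi(n)^2\bigr).
\end{equation}
The corrected mass of Section~\ref{sec:mass} shows that the part of
$\psi$ orthogonal to $\phi(n)$ stays small up to the blow-up time.

\paragraph{The invariant cone.}
If $V$ is a cavity, then so is $\Delta(\phi(V)^2)$. Hence
\eqref{eq:slow} preserves the cone of cavities. Along this flow the
central intensity $h=M\phi(V)(0)^2$ increases. The curvature $u$ of
the cavity at the origin satisfies $u''\asymp hu$, and we use
$\lambda=u^{-1/4}$ as the length scale. The danger is a ground state
much wider than $\lambda$. We exclude it by comparing the depth
accumulated by the cavity with the Hardy constant $1/4$. This gives
$h\asymp\lambda^{-3}$ and then $-\lambda'\asymp\lambda^{-1/2}$.

\paragraph{Decomposition of the density.}
The true density need not be a cavity. We write $n=V+w$ and let $V$
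absorb the response of the ground state to $w$ on a large ball around
the core. The cone inequalities are strict on this ball, so $V$
remains a cavity. The equation for $w$ then has no linear term of
order one, and $w$ stays small.

\paragraph{High derivatives.}
At order ten, the growth allowed by scaling exceeds the growth
produced by the coupling. Damping of this kind is familiar in
self-similar problems; see for instance \cite{MRRS}. Here it follows
by comparison with a power of $u$.

\section{Notation}

Constants $c,C>0$ depend only on $(M,U,W)$, and $A\asymp B$ means
$cB\le A\le CB$. Further dependence is shown by a subscript. We write
$r=|x|$ and $\pair fg=\int f\bar g$. A dot denotes the time derivative
of a field.

\subsection{Rescaled fields and norms}

Put $\eps=\lambda_0^{1/2}$ and replace $(\psi,n)$ by
$(\lambda_0^{3/2}\psi,\lambda_0^2n)(\lambda_0^{3/2}t,\lambda_0x)$.
The system becomes
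\begin{equation}\label{eq:Zeps}
 \ii\eps\dot\psi=H\psi,\qquad
 \ddot n-\eps^2\Delta n=\Delta|\psi|^2,\qquad H=-\Delta+n .
\end{equation}
Its data are within distance $\delta$ of $(\sqrt M\phi(U),U,W)$. We use
these variables until the end of Section~\ref{sec:closure}. For the
length $\lambda=\lambda(t)$ defined in \eqref{eq:defs}, set
\[
 \norm f_{m,\beta}=\norm{\lambda^\beta f(\lambda\,\cdot)}_{H^m}.
\]

\subsection{Radial operators}

For radial functions and $m>0$, define
\[
 D=-\frac1r\partial_r,\qquad \Theta=r\partial_r,\qquad
 A_mf(r)=\int_0^1f(sr)s^{m-1}\dd s .
\]
Thus $Df\ge0$ means that $f$ is nonincreasing. The operator $A_m$
preserves positivity and inverts $\Theta+m$ on functions that are
regular at the origin. Direct calculation gives
\begin{equation}\label{eq:algebra}
\begin{gathered}
 D\Theta=(\Theta+2)D,\qquad DA_m=A_{m+2}D,\qquad
 D(r^2f)=-(\Theta+2)f,\\
 \Delta=-(\Theta+3)D=r^2D^2-3D .
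\end{gathered}
\end{equation}
Since $Df(r)=-\int_0^1f''(sr)\dd s$, the function $D^jf$ is continuous
for $f\in H^{2j+2}$, and $\norm{D^jf}_\infty\le C\norm f_{H^{2j+2}}$.

For radial $V\in H^6$ and $j=1,2,3$, put
\[
 V_j=-D^{j-1}A_3V,\qquad\text{so that}\qquad (\Delta f)_j=D^jf .
\]
The mean of $V$ over $\{|x|<r\}$ is $-3V_1(r)$. Hence $V$ is a cavity
exactly when $V_3\ge0$, and the cavities form a closed convex cone in
$H^6$. The functions $V_1$ and $V_2=r^{-2}(V+3V_1)$ tend to zero at
infinity. For a cavity they are therefore nonnegative and
nonincreasing, and $V_2(0)>0$ unless $V=0$.

\subsection{Ground states}

When $E(V)>0$, let $S_V$ be the inverse of $-\Delta+V+E(V)$ on
$\phi(V)^\perp$, extended by zero on $\phi(V)$. For $B\ge1$, let
$\mathcal V_B$ be the set of real radial $V$ with
$\norm V_{H^6}\le B$ and $E(V)\ge1/B$.

\begin{lemma}[Uniform ground-state estimates]\label{lem:gs}
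For $V,\tilde V\in\mathcal V_B$ and $L\ge1$,
\begin{gather*}
 \norm{S_V}_{L^2\to L^2}+\norm{\phi(V)}_{H^8}\le C_B,\qquad
 \norm{\phi(V)}_{L^2(r>L)}\le C_B/L,\\
 \norm{\phi(V)-\phi(\tilde V)}_{H^8}\le C_B\norm{V-\tilde V}_{H^6}.
\end{gather*}
If also $\norm V_{H^{10}}\le B$, then $\norm{\phi(V)}_{H^{12}}\le C_B$.
Along a $C^1$ path of potentials, at a time when $V\in\mathcal V_B$,
\[
 \dot E=-\int\dot V\phi^2,\qquad \dot\phi=-S_V(\dot V\phi),\qquad
 \norm{\dot S_V}_{L^2\to L^2}\le C_B\norm{\dot V}_\infty .
\]
\end{lemma}

The proof is in Appendix~\ref{app:gs}. We also use the standard fact
that $\phi(V)$ and its gradient decay exponentially.

\section{Decomposition and bootstrap conditions}\label{sec:boot}

\subsection{The cavity component}

Fix a smooth radial cutoff $0\le\chi\le1$ that equals one for $r\le1$
and zero for $r\ge2$. Let $R\ge1$ be a parameter. For radial $V\in H^6$
with $E(V)>0$ and $V_2(0)>0$, define
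\begin{equation}\label{eq:defs}
 u=V_2(0),\qquad \lambda=u^{-1/4},\qquad
 \rho=M\phi(V)^2,\qquad h=\rho(0).
\end{equation}
Given the solution of \eqref{eq:Zeps}, and as long as $E(n)>0$, put
\[
 \rho_n=M\phi(n)^2,\qquad \chi_R=\chi\Bigl(\frac x{R\lambda}\Bigr),\qquad
 \sigma=\rho+\chi_R(\rho_n-\rho).
\]
We define $V(t)$ by
\begin{equation}\label{eq:V}
 \ddot V=\Delta\sigma,\qquad V(0)=U,\qquad \dot V(0)=W .
\end{equation}
By Lemma~\ref{lem:gs}, the right side is continuous in $t$ and locally
Lipschitz in $V$, with values in $H^6$. Thus \eqref{eq:V} is an
ordinary differential equation in $H^6$. It has a unique solution as
long as $E(V)$, $E(n)$ and $u$ remain positive. The remainder $w=n-V$
satisfies
\begin{equation}\label{eq:w}
 \ddot w=\eps^2\Delta n+\Delta(|\psi|^2-\rho_n)
 +\Delta\bigl[(1-\chi_R)(\rho_n-\rho)\bigr].
\end{equation}

\subsection{Bootstrap assumptions and improvement}

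Let $K\ge1$ and $0<\eta<1$. We say that the bootstrap holds on
$[0,t_1]$ if $(\psi,n)$ and $V$ exist there and
\begin{gather}
 V\text{ and }\dot V\text{ are cavities},\qquad
 |D^j(\sigma-\rho)|\le\tfrac1{100}D^j\rho\quad(j=1,2,3),\label{eq:B1}\\
 \norm\psi_{12,3/2}+\norm n_{10,2}+\norm{\dot n}_{10,7/2}\le K,\label{eq:B2}\\
 \norm w_{6,2}+\norm{\dot w}_{6,7/2}\le\eta .\label{eq:B3}
\end{gather}

\begin{proposition}[Improvement of the bootstrap]\label{prop:boot}
One can choose $K$, then $R$, then $\eta$, and finally $\delta_*$, so
that the following holds. If the bootstrap holds on $[0,t_1]$, then on
this interval \eqref{eq:B2} holds with $K/2$, \eqref{eq:B3} holds with
$\eta/2$, and
\begin{equation}\label{eq:B1strict}
 \norm{D^j(\sigma-\rho)}_\infty\le\tfrac1{200}\min_{r\le2R\lambda}D^j\rho,
 \qquad j=1,2,3 .
\end{equation}
\end{proposition}

Section~\ref{sec:cavity} uses only \eqref{eq:B1}, so its constants do
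not depend on $K$, $R$ or $\eta$. Section~\ref{sec:energy} treats
\eqref{eq:B2} and \eqref{eq:B3}. The parameters are fixed in
Section~\ref{sec:closure}.

\section{Convexity and the collapse of the cavity}\label{sec:cavity}

\subsection{The ground state in a cavity}

Let $V\in H^6$ be radial with $E=E(V)>0$. Write $\phi=\phi(V)$ and
\[
 g=\frac{D\phi}\phi,\qquad q=A_5(g^2),\qquad\text{so that}\qquad
 \rho(r)=h\exp\Bigl(-2\int_0^rsg(s)\dd s\Bigr).
\]
By \eqref{eq:algebra}, the equation $\Delta\phi=(V+E)\phi$ reads
$-(\Theta+3)g+r^2g^2=V+E$. Applying $A_3$ and then $D$ gives
\begin{align}
 g&=V_1-\tfrac13E+A_3(r^2g^2),\label{eq:ric1}\\
 Dg&=V_2-A_5(\Theta+2)g^2=V_2-g^2+3q .\label{eq:ric2}
\end{align}
It follows that
\begin{equation}\label{eq:D2}
 D^2\phi=\phi(V_2+3q),\qquad D\rho=2g\rho,\qquad
 D^2\rho=2\rho(V_2+g^2+3q).
\end{equation}

If $V_2\ge0$, then $g>0$. Indeed, $D\phi$ is then nonincreasing and
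tends to zero, so it is nonnegative. It is positive at the origin
because $\phi$ is not constant. Hence $q>0$ everywhere, and $D\phi$ is
strictly decreasing and positive.

The derivatives of \eqref{eq:ric2} in $r$ and in $t$ are both
controlled by the following comparison principle.

\begin{lemma}[Sign lemma]\label{lem:sign}
Assume $V_2\ge0$ and let $m\ge5$. Suppose that a radial function
$Y\in C^2(\R^3)$ satisfies
\[
 DY+2gY\ge6A_m(gY),\qquad r^3\rho Y\to0\quad(r\to\infty).
\]
Then $Y\ge0$.
\end{lemma}

\begin{proof}
The positive function $G=\rho^{-1}A_3\rho$ solves
$(\Theta+3)G-2r^2gG=1$. Applying $D$ and then $A_5$ gives
$DG+2gG=6A_5(gG)$. Also $r^3\rho G$ has a positive limit at infinity,
so $Y/G\to0$.

If $Y$ is negative somewhere, then $Y/G$ attains a negative minimum
$-\kappa$ at some $r_0\ge0$. The function $Z=Y+\kappa G$ is
nonnegative, vanishes at $r_0$, and is positive for large $r$. Since
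$A_5\ge A_m$ on nonnegative functions,
\[
 D(\rho Z)=\rho(DZ+2gZ)\ge6\rho A_m(gZ)\ge0 .
\]
Thus $\rho Z$ is nonincreasing, which is a contradiction.
\end{proof}

\begin{lemma}[Shape of the ground state]\label{lem:shape}
Let $V$ be a cavity with $E(V)>0$. Then $g$ is nonincreasing, and
\begin{gather}
 0<g^2\le\tfrac52u,\qquad D^j\rho\ge\rho g^j\quad(j=1,2,3),\label{eq:pos}\\
 2hu\le D^2\rho(0)\le10hu,\qquad
 D^3\rho\le2h\norm{V_3}_\infty+Chu^{3/2},\label{eq:origin}\\
 D^j\rho\le Ch(\lambda+r)^{-2j}\quad(j=1,2),\qquad
 |\nabla\phi|\le C\phi(0)/\lambda .\label{eq:decay}
\end{gather}
\end{lemma}

\begin{proof}
Applying $D$ to \eqref{eq:ric2} shows that $Y=Dg$ satisfies
\[
 DY+2gY=V_3+6A_7(gY).
\]
The function $\rho Y=M(\phi D^2\phi-(D\phi)^2)$ decays exponentially.
Lemma~\ref{lem:sign} gives $Dg\ge0$. At the origin, \eqref{eq:ric2}
becomes $Dg(0)=u-\frac25g(0)^2$, and therefore
$g^2\le g(0)^2\le\frac52u$. It follows that $q\le u/2$ and
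$Dg\le\frac52u$. By \eqref{eq:D2},
$D^2\rho(0)=2h(u+\frac85g(0)^2)$ and
\[
 D^3\rho=2gD^2\rho+2\rho\bigl(V_3+2gDg+6A_7(gDg)\bigr).
\]
All terms on the right are nonnegative. These formulas prove
\eqref{eq:pos} and \eqref{eq:origin}.

If $f\ge0$ and $Df$ is nonnegative and nonincreasing, then
$Df\le Df(0)$ and $\frac38r^2Df(r)\le f(r/2)$. Applying this to
$f=\rho$, $f=D\rho$ and $f=\phi$ proves \eqref{eq:decay}.
\end{proof}

\begin{lemma}[Monotonicity in time]\label{lem:mono}
Let $V(t)$ be a $C^1$ path in $H^6$ such that $V$ and $\dot V$ are
cavities and $E(V)>0$. Then $g(t,r)$, $h(t)$ and $E(V(t))$ are
nondecreasing in $t$, and $\rho(t,r)/h(t)$ is nonincreasing in $t$.
\end{lemma}

\begin{proof}
Differentiation of \eqref{eq:ric2} in time gives
$D\dot g+2g\dot g=\dot V_2+6A_5(g\dot g)$. The function
$\rho\dot g=M(\phi D\dot\phi-\dot\phi D\phi)$ decays exponentially,
since $\dot\phi\in H^8$. Lemma~\ref{lem:sign} yields $\dot g\ge0$.
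Thus $\rho/h$ is nonincreasing in $t$. As $\int\rho=M$ is fixed, $h$
is nondecreasing. Finally $r^2\dot V=-\partial_r(r^3\dot V_1)$, so
\[
 \dot E=-\int\dot V\phi^2
 =-4\pi\int_0^\infty r^3\dot V_1\,\partial_r(\phi^2)\dd r\ge0 .\qedhere
\]
\end{proof}

\subsection{Integration along the collapse}

For the rest of this section assume \eqref{eq:B1} on $[0,t_1]$. By
\eqref{eq:V} we have $\ddot V_j=D^j\sigma$. Hence \eqref{eq:origin} gives
\begin{equation}\label{eq:u}
 1.98\,hu\le u''\le10.1\,hu,\qquad u(0)=U_2(0)>0,\qquad u'(0)=W_2(0)>0 .
\end{equation}
In particular, $u$ is strictly increasing and $\lambda$ is strictly
decreasing. Put $y=u'/u>0$.

\begin{lemma}[Comparison with powers of $u$]\label{lem:ode}
On $[0,t_1]$ the following statements hold.

\textup{(a)} $y\le C\sqrt h$, and $y(s)\le Cy(t)$ for $s\le t$.

\textup{(b)} Let $\beta>0$. If a $C^2$ function $f$ with values in a
Banach space satisfies $\norm{\ddot f}\le Bh\lambda^{-\beta}$, then
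\[
 \norm f+y^{-1}\norm{\dot f}
 \le C_\beta\bigl(B+\norm{f(0)}+\norm{\dot f(0)}\bigr)\lambda^{-\beta}.
\]

\textup{(c)} Let $\gamma\ge1$ and $0\le b<1.98\gamma$. If a continuous
function $f\ge0$ satisfies
\[
 f(t)\le B(1+t)+\int_0^t(t-s)\,h\,(bf+Bu^\gamma)\dd s,
\]
then $f\le C_{b,\gamma}Bu^\gamma$.
\end{lemma}

\begin{proof}
By \eqref{eq:u}, $1.98h\le y'+y^2\le10.1h$. Since $h$ is nondecreasing,
\[
 y(t)\le\max\{y(0),\sqrt{10.1h(t)}\},\qquad
 y(t)\ge\min\{y(s),\sqrt{1.98h(s)}\}\quad(s\le t).
\]
The first bound gives $y\le C\sqrt h$. The second then completes (a).

For (b), let $\gamma=\beta/4$, so that $u^\gamma=\lambda^{-\beta}$.
We have $\int_0^tyu^\gamma\le u(t)^\gamma/\gamma$. Integration by parts
and (a) give
\[
 1.98\int_0^thu^\gamma\le\int_0^t(y'+y^2)u^\gamma
 \le y(t)u(t)^\gamma+\int_0^ty^2u^\gamma\le C_\beta\,y(t)u(t)^\gamma .
\]
Also $yu^\gamma\ge c_\beta$. This proves the bound for $\dot f$, and
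one more integration proves the bound for $f$.

For (c), note that $(u^\gamma)''\ge1.98\gamma hu^\gamma$. If $\kappa$
is large, the function $\bar f=\kappa Bu^\gamma$ satisfies
$\bar f''\ge h(b\bar f+Bu^\gamma)$, $\bar f(0)\ge B$ and
$\bar f'(0)\ge B$. Thus $f-\bar f\le b\int_0^t(t-s)h(f-\bar f)\dd s$,
and Gronwall's lemma gives $f\le\bar f$.
\end{proof}

\subsection{Scale-invariant bounds}

\begin{proposition}[Collapse of the cavity]\label{prop:cavity}
If \eqref{eq:B1} holds on $[0,t_1]$, then on this interval
\begin{gather}
 -\lambda'\asymp\lambda^{-1/2},\qquad y\asymp\lambda^{-3/2},\qquad
 h\asymp\lambda^{-3},\qquad E(V)\asymp\lambda^{-2},\label{eq:rates}\\
 c(\lambda+r)^{-2}\le g\le C\lambda^{-2},\label{eq:g}\\
 \lambda^2\norm V_\infty+\lambda^{1/2}\norm V_2
 +\lambda^{7/2}\norm{\dot V}_\infty+\lambda^2\norm{\dot V}_2\le C .\label{eq:low}
\end{gather}
\end{proposition}

\begin{proof}
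\paragraph{Step 1. Upper bounds for the cavity.}
By \eqref{eq:B1}, \eqref{eq:decay} and $\Delta=r^2D^2-3D$, we have
$|\ddot V|\le Ch(\lambda+r)^{-2}$. Hence
$\norm{\ddot V}_\infty\le Ch\lambda^{-2}$ and
$\norm{\ddot V}_2\le Ch\lambda^{-1/2}$. Lemma~\ref{lem:ode}(b) gives
\begin{equation}\label{eq:low0}
 \norm V_\infty+y^{-1}\norm{\dot V}_\infty\le C\lambda^{-2},\qquad
 \norm V_2+y^{-1}\norm{\dot V}_2\le C\lambda^{-1/2}.
\end{equation}
In particular, $V_1\le C\lambda^{-2}$ and $E(V)\le C\lambda^{-2}$.

Next, \eqref{eq:origin} gives
$0\le\ddot V_3\le h(2.02\norm{V_3}_\infty+Cu^{3/2})$. We apply
Lemma~\ref{lem:ode}(c) to $f=\norm{V_3}_\infty$ with $b=2.02$ and
$\gamma=3/2$. The result is
\begin{equation}\label{eq:V3}
 \norm{V_3}_\infty\le C\lambda^{-6}.
\end{equation}

\paragraph{Step 2. The lower bound for $g$.}
By \eqref{eq:V3}, there is a fixed $r_1>0$ such that $V_2\ge u/2$ for
$r\le2r_1\lambda$. On the same ball $\phi\ge c\phi(0)$, because
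$g\le C\lambda^{-2}$ by \eqref{eq:pos}. From \eqref{eq:D2},
\[
 D\phi(r_1\lambda)\ge\int_{r_1\lambda}^{2r_1\lambda}s\,\phi V_2\dd s
 \ge c\phi(0)\lambda^{-2}.
\]
Thus $g(t,r_1\lambda(t))\ge c\lambda(t)^{-2}$ at every time. Since $g$
is nonincreasing in $r$, this proves \eqref{eq:g} for
$r\le r_1\lambda(t)$.

If $r_1\lambda(t)\le r\le r_1\lambda(0)$, choose $s\le t$ with
$r=r_1\lambda(s)$. Lemma~\ref{lem:mono} gives
$g(t,r)\ge g(s,r)\ge cr^{-2}$.

For $r\ge r_1\lambda(0)$ use $g(t,r)\ge g(0,r)>0$. The function
$r\phi(U)$ is convex for large $r$ and tends to zero. It is therefore
eventually decreasing, which means that $r^2g(0,r)\ge1$ for large $r$.
This completes \eqref{eq:g}.

The integral of $r(1+r)^{-2}$ diverges. Hence \eqref{eq:g} provides a
fixed $L_0\ge1$ such that
\begin{equation}\label{eq:drop}
 \rho(s,L_0\lambda(s))\le\tfrac1{10}h(s),\qquad 0\le s\le t_1 .
\end{equation}

\paragraph{Step 3. The lower bound for the binding energy.}
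Fix $s\le t$ and set
\[
 L=L_0\lambda(s),\qquad X=\log\frac{\lambda(s)}{\lambda(t)},\qquad
 J=\int_s^t(t-\tau)h(\tau)\dd\tau,\qquad
 \Omega(\tau)=\int_0^LrV_1(\tau,r)\dd r .
\]
We first bound $\Omega(t)$ from below. Both $\Omega$ and $\Omega'$ are
nonnegative. By \eqref{eq:drop} and Lemma~\ref{lem:mono},
$\rho(\tau,L)\le h(\tau)/10$ for $\tau\ge s$. For these times,
\[
 \Omega''=\int_0^LrD\sigma\dd r\ge0.99\,(h-\rho(L))\ge0.89\,h .
\]
Thus $\Omega(t)\ge0.89J$. On the other hand, $(\log u)''\le10.1h$, and
$(t-s)y(s)\le C(t-s)\sqrt{h(s)}\le C\sqrt J$. Therefore
\[
 4X=\log\frac{u(t)}{u(s)}\le10.1J+C\sqrt J\le10.4J+C .
\]
Since $0.89/2.6>1/3$, we obtain
\begin{equation}\label{eq:Omlow}
 \Omega(t)\ge\tfrac13X-C .
\end{equation}

For the upper bound we use a test function at time $t$. With
$\lambda=\lambda(t)$, let
\[
 f=\lambda^{-1/2}\ \text{ on }[0,\lambda],\qquad
 f=r^{-1/2}\ \text{ on }[\lambda,L],\qquad
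 f=L^{-1/2}(2-r/L)_+\ \text{ on }[L,\infty).
\]
This function is nonincreasing, and $f^2\le1/r$. Since $V_1\ge0$,
\begin{gather*}
 \frac1{4\pi}\int Vf^2=\int_0^\infty r^3V_1\,\partial_r(f^2)\dd r
 \le-\int_\lambda^LrV_1\dd r,\\
 \frac1{4\pi}\int|\nabla f|^2=\frac14\log\frac L\lambda+\frac73,\qquad
 \frac1{4\pi}\int f^2\le2L^2 .
\end{gather*}
Insert these bounds in $\int(|\nabla f|^2+Vf^2)\ge-E(V)\int f^2$. By
Step~1, $\int_0^\lambda rV_1\dd r\le C$. Hence
\begin{equation}\label{eq:Omup}
 \Omega(t)\le\tfrac14X+C+CE(V(t))\lambda(s)^2 .
\end{equation}

Comparison of \eqref{eq:Omlow} and \eqref{eq:Omup} gives a fixed $C_1$
such that
\[
 X\le C_1+C_1E(V(t))\lambda(s)^2\qquad\text{for all }s\le t .
\]
If $\lambda(t)\le\e^{-2C_1}\lambda(0)$, choose $s$ with $X=2C_1$. Then
$E(V(t))\ge\e^{-4C_1}\lambda(t)^{-2}$. Otherwise $\lambda(t)\ge c$, and
we use $E(V(t))\ge E(U)$. In both cases $E(V)\asymp\lambda^{-2}$.

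\paragraph{Step 4. The central intensity and the speed.}
The bound $g\le C\lambda^{-2}$ gives $\rho\ge ch$ for $r\le\lambda$, so
$h\lambda^3\le CM$. Conversely,
\[
 c\lambda^{-2}\le E(V)\le-\int V\phi^2\le\norm V_2\,\phi(0)
 \le C\lambda^{-1/2}h^{1/2}.
\]
Thus $h\asymp\lambda^{-3}=u^{3/4}$, and \eqref{eq:u} becomes
$u''\asymp u^{7/4}$. Multiply by $u'$ and integrate. Since $u'(0)>0$,
we get $(u')^2\asymp u^{11/4}$, that is, $y\asymp\lambda^{-3/2}$. Now
$-\lambda'=\lambda y/4$ completes \eqref{eq:rates}, and
\eqref{eq:low0} gives \eqref{eq:low}.
\end{proof}

\section{Corrected mass and energy estimates}\label{sec:energy}

In this section the full bootstrap holds on $[0,t_1]$, and
$\delta,\eps\le1$. We have
$|E(n)-E(V)|\le\norm w_\infty\le C\eta\lambda^{-2}$. For small $\eta$,
it follows that $E(n)\asymp\lambda^{-2}$. Both $\lambda^2n(\lambda\cdot)$
and $\lambda^2V(\lambda\cdot)$ then belong to $\mathcal V_B$, with $B$
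depending only on $K$ and $(M,U,W)$. Lemma~\ref{lem:gs} applies to
them after scaling.

\subsection{Density response and the corrected mass}\label{sec:mass}

In this subsection $\phi$, $E$ and $S$ refer to the full density $n$. Put
\[
 a=\pair\psi\phi,\qquad z=\psi-a\phi,\qquad b=\pair\psi{\dot\phi}.
\]

\begin{lemma}[Mass outside the ground state]\label{lem:mass}
For $0\le s\le t\le t_1$,
\begin{equation}\label{eq:adiabatic}
 \bigl|\norm{z(t)}_2-\norm{z(s)}_2\bigr|\le C_K\eps\lambda(s)^{1/2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:zsmall}
\begin{gathered}
 \norm z_2+\bigl||a|^2-M\bigr|\le C_K(\delta+\eps),\\
 \norm z_{8,3/2}+\norm{|\psi|^2-\rho_n}_{8,3}\le C_K(\delta+\eps)^{1/3}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Since $\phi$ is the ground state of $H$ itself, \eqref{eq:Zeps} gives
\[
 \ii\eps\dot a=-Ea+\ii\eps b,\qquad
 \ii\eps\dot z=Hz-\ii\eps a\dot\phi-\ii\eps b\phi .
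\]
The source $a\dot\phi$ has size $\lambda^{-3/2}$, whose time integral
diverges as $\lambda\to0$. We remove it by subtracting its response.
Let $\Gamma=S^2(\dot n\phi)$, so that $\Gamma\perp\phi$ and
$(H+E)\Gamma=-\dot\phi$. The corrected error $\zeta=z+\ii\eps a\Gamma$
satisfies
\[
 \ii\eps\dot\zeta=H\zeta-\ii\eps b\phi-\eps^2(b\Gamma+a\dot\Gamma).
\]
The operator $H$ is self-adjoint and $\zeta\perp\phi$. Hence only the
last term changes the mass of $\zeta$:
\begin{equation}\label{eq:zeta}
 \bigl|\norm{\zeta(t)}_2-\norm{\zeta(s)}_2\bigr|
 \le\eps\int_s^t\norm{b\Gamma+a\dot\Gamma}_2\dd\tau .
\end{equation}

By \eqref{eq:B2} and the wave equation,
$\norm{\dot n}_\infty\le C_K\lambda^{-7/2}$ and
$\norm{\ddot n}_\infty\le C_K\lambda^{-5}$. Lemma~\ref{lem:gs} gives
$\norm S\le C_K\lambda^2$ and
$\norm{\dot S}\le C_K\lambda^4\norm{\dot n}_\infty$. It follows that
\[
 \norm{\dot\phi}_2\le C_K\lambda^{-3/2},\qquad
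 \norm\Gamma_2\le C_K\lambda^{1/2},\qquad
 \norm{\dot\Gamma}_2\le C_K\lambda^{-1}.
\]
The integrand in \eqref{eq:zeta} is thus at most $C_K\lambda^{-1}$. By
\eqref{eq:rates}, $\int_s^t\lambda^{-1}\dd\tau\le C\lambda(s)^{1/2}$.
Together with $\norm{\zeta-z}_2\le C_K\eps\lambda^{1/2}$, this proves
\eqref{eq:adiabatic}.

Initially $\norm{z(0)}_2\le C_K\delta$. Mass conservation gives
$|a|^2=\norm{\psi(0)}_2^2-\norm z_2^2$. This proves the first line of
\eqref{eq:zsmall}. By \eqref{eq:B2} and Lemma~\ref{lem:gs},
$\norm z_{12,3/2}\le C_K$. The second line follows by interpolation
and the algebra property of $H^8$.
\end{proof}

\subsection{The density remainder}

\begin{lemma}[Estimates for the remainder]\label{lem:w}
On $[0,t_1]$,
\begin{gather}
 \norm w_{6,2}+\norm{\dot w}_{6,7/2}
 \le C_K\bigl[(\delta+\eps)^{1/3}+(R^{-1/3}+\eta)\eta\bigr],\label{eq:wbound}\\
 \norm{D^j(\sigma-\rho)}_\infty\le C_{K,R}\,\eta\min_{r\le2R\lambda}D^j\rho,
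 \qquad j=1,2,3.\label{eq:conebound}
\end{gather}
\end{lemma}

\begin{proof}
Put $d=\phi(n)-\phi(V)$. Lemma~\ref{lem:gs} and \eqref{eq:B3} give
\begin{equation}\label{eq:d}
 \norm d_{8,3/2}\le C_K\eta,\qquad
 \norm{(1-\chi_R)\phi(n)}_{8,3/2}\le C_KR^{-1/3}.
\end{equation}
For the second bound we interpolated the $L^2$ tail with the $H^{12}$
norm. Since $\rho_n-\rho=M(2\phi(n)-d)d$,
\[
 \norm{(1-\chi_R)(\rho_n-\rho)}_{8,3}\le C_K(R^{-1/3}+\eta)\eta .
\]
Also $\norm{\eps^2\Delta n}_{6,5}\le C\eps^2\lambda K$. By \eqref{eq:w}
and \eqref{eq:zsmall}, $\norm{\ddot w}_{6,5}$ is bounded by an
expression $B$ of the form of the right side of \eqref{eq:wbound}. As
$h\asymp\lambda^{-3}$, this says that
\[
 \norm{\nabla^m\ddot w}_2\le CBh\lambda^{-m-1/2},\qquad 0\le m\le6 .
\]
The data of $w$ have norm at most $\delta$. Lemma~\ref{lem:ode}(b),
with $\beta=m+\frac12$ and $y\asymp\lambda^{-3/2}$, proves
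\eqref{eq:wbound}.

By \eqref{eq:d}, $\norm{\sigma-\rho}_{8,3}\le C_K\eta$. Hence
$\norm{D^j(\sigma-\rho)}_\infty\le C_K\eta\lambda^{-3-2j}$. For
$r\le2R\lambda$, the estimates \eqref{eq:pos}, \eqref{eq:rates} and
\eqref{eq:g} give $D^j\rho\ge\rho g^j\ge c_R\lambda^{-3-2j}$. This
proves \eqref{eq:conebound}.
\end{proof}

\subsection{The top-order energy}

\begin{lemma}[High derivatives]\label{lem:top}
There is $C_0$, depending only on $(M,U,W)$, with the following
property. If $\eta$, $\delta$ and $\eps$ are small in terms of $K$,
then on $[0,t_1]$
\[
 \norm\psi_{12,3/2}+\norm n_{10,2}+\norm{\dot n}_{10,7/2}
 +\eps\lambda^{12}\norm{\nabla\Delta^5n}_2\le C_0K^{11/12}.
\]
\end{lemma}

\begin{proof}
\paragraph{Low norms.}
By \eqref{eq:zsmall} and \eqref{eq:d}, the quantities
$\norm{\psi-a\phi(V)}_{8,3/2}$ and $||a|^2-M|$ are as small as we
wish. With \eqref{eq:decay} and \eqref{eq:rates}, this gives
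\begin{equation}\label{eq:psiinf}
 0.9\,h\le|\psi(t,0)|^2\le\norm\psi_\infty^2\le1.1\,h,\qquad
 \norm{\nabla\psi}_\infty\le C\lambda^{-5/2}.
\end{equation}
By \eqref{eq:B3}, the bounds \eqref{eq:low} also hold for $n$ in place
of $V$. None of these constants depends on $K$. Interpolation between
the $L^2$ bounds and \eqref{eq:B2} yields
\begin{equation}\label{eq:interp}
 \norm\psi_{11,3/2}+\norm n_{9,2}+\norm{\dot n}_{9,7/2}\le CK_1,
 \qquad K_1:=K^{11/12}.
\end{equation}

\paragraph{The leading terms.}
We claim that
\begin{align}
 \norm{\Delta^6|\psi|^2-2\operatorname{Re}(\bar\psi\Delta^6\psi)}_2
   &\le CK_1\lambda^{-27/2},\label{eq:lead1}\\
 \norm{H^6\psi-\Delta^6\psi+\psi\Delta^5n}_2&\le CK_1\lambda^{-12},\label{eq:lead2}\\
 \norm{(\partial_tH^6)\psi+\psi\Delta^5\dot n}_2&\le CK_1\lambda^{-27/2}.\label{eq:lead3}
\end{align}
Here $H^6$ is the sixth power of the operator $H$. By scaling we may
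take $\lambda=1$. We use the Moser inequality
\[
 \norm{\partial^{\alpha_1}f_1\cdots\partial^{\alpha_p}f_p}_2
 \le C\sum_i\norm{f_i}_{H^m}\prod_{k\ne i}\norm{f_k}_\infty,
 \qquad m=\sum_i|\alpha_i| .
\]
Each term in \eqref{eq:lead1} has ten derivatives distributed over
$\nabla\psi$ and $\nabla\bar\psi$. Each term in \eqref{eq:lead2} has
$p\ge1$ factors $n$, one factor $\psi$, and $12-2p$ derivatives. If
$p\ge2$, there are at most eight derivatives. If $p=1$, at least one
derivative falls on $\psi$, so nine derivatives are distributed over
$n$ and $\nabla\psi$. The terms in \eqref{eq:lead3} are the same, with
one factor $n$ replaced by $\dot n$. The claim now follows from
\eqref{eq:interp} and the $L^\infty$ bounds for $\psi$, $\nabla\psi$,
$n$ and $\dot n$.

\paragraph{The coupled inequality.}
Define
\[
 \mathcal N=\bigl(\norm{\Delta^5\dot n}_2^2
      +\eps^2\norm{\nabla\Delta^5n}_2^2\bigr)^{1/2},\qquad
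 F(t)=\norm{\Delta^5n(0)}_2+\int_0^t\mathcal N\dd s .
\]
Then $\norm{\Delta^5n}_2\le F$. The function $\xi=H^6\psi$ is
continuous in $L^2$ and solves
$\ii\eps\dot\xi=H\xi+\ii\eps(\partial_tH^6)\psi$ in $H^{-2}$. The
source is continuous in $L^2$, and the propagator of the bounded real
potential $n$ is unitary. Use Duhamel's formula, \eqref{eq:lead3},
\eqref{eq:psiinf} and the monotonicity of $h$. Since
$\int_0^t\lambda^{-27/2}\dd s\le C\lambda(t)^{-12}$ by
\eqref{eq:rates}, we get
\[
 \norm\xi_2\le\sqrt{1.1h}\,F+CK_1\lambda^{-12}.
\]
By \eqref{eq:lead2}, it follows that
\begin{equation}\label{eq:psitop}
 \norm{\Delta^6\psi}_2\le2\sqrt{1.1h}\,F+CK_1\lambda^{-12}.
\end{equation}
The energy inequality for the wave equation and \eqref{eq:lead1} now give
\begin{equation}\label{eq:Ntop}
 \mathcal N(t)\le\mathcal N(0)+\int_0^t\norm{\Delta^6|\psi|^2}_2\dd s
 \le C+\int_0^th\bigl(4.4F+CK_1\lambda^{-21/2}\bigr)\dd s .
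\end{equation}
Integrate once more. We have $\lambda^{-21/2}=u^{21/8}$ and
$4.4<1.98\cdot\frac{21}8$. Thus Lemma~\ref{lem:ode}(c) applies and
gives $F\le CK_1\lambda^{-21/2}$. Then \eqref{eq:psitop} and
\eqref{eq:Ntop} yield
$\norm{\Delta^6\psi}_2+\mathcal N\le CK_1\lambda^{-12}$. Adding the
$L^2$ bounds completes the proof.
\end{proof}

\section{Bootstrap closure and blow-up asymptotics}\label{sec:closure}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
Choose $K$ so that $C_0K^{11/12}\le K/2$, and so that \eqref{eq:B2}
holds at $t=0$ with $K/2$ whenever $\delta\le1$. With the constants of
Lemma~\ref{lem:w}, choose $R$ so that $C_KR^{-1/3}\le1/8$. Then choose
$\eta$ so that $C_K\eta\le1/8$ and $C_{K,R}\eta\le1/200$. Finally
choose $\delta_*$ so that $C_K(\delta+\eps)^{1/3}\le\eta/4$. We also
take $\eta$ and $\delta_*$ as small as Lemma~\ref{lem:top} requires.
Lemmas~\ref{lem:w} and~\ref{lem:top} give the improved bounds.
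\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\paragraph{Step 1. Propagation of the cone.}
Suppose that $V(t_1)$ and $\dot V(t_1)$ are cavities and that the
improved bounds of Proposition~\ref{prop:boot} hold at time $t_1$. We
show that the bootstrap conditions persist for a short time after
$t_1$. For \eqref{eq:B2} and \eqref{eq:B3} this follows from
continuity.

Let $t$ be close to $t_1$, and let $V$ be any cavity close to $V(t_1)$
in $H^6$. Then the inequality in \eqref{eq:B1} holds for the
corresponding $\sigma$ and $\rho$. On $r\le2R\lambda$ it follows by
continuity from \eqref{eq:B1strict}, whose right side is positive. On
$r>2R\lambda$ we have $\sigma=\rho$ and $D^j\rho>0$. In particular
$(\Delta\sigma)_3=D^3\sigma\ge0$, so $\Delta\sigma$ is a cavity.

Now solve \eqref{eq:V} for $t\ge t_1$ by Picard iteration, starting
from $V(t_1)+(t-t_1)\dot V(t_1)$. All iterates and their time
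derivatives are cavities. The cone is closed, so the same holds for
the limit. This proves \eqref{eq:B1} for a short time.

\paragraph{Step 2. The maximal interval.}
At $t=0$ the improved bounds hold if $\delta_*$ is small, by
\eqref{eq:data}, Lemma~\ref{lem:gs} and \eqref{eq:pos}. By Step~1, the
bootstrap holds on a maximal interval $[0,t_*)$ with $t_*>0$. By
\eqref{eq:rates}, $-(\lambda^{3/2})'\asymp1$ there, so $t_*\le C$.

Suppose that $\lambda$ has a positive limit at $t_*$.
Lemma~\ref{lem:top} then bounds the solution in $\X$, so it extends
past $t_*$. The function $\ddot V$ is bounded in $H^6$, so $V$ and
$\dot V$ have limits at $t_*$, which are cavities. The quantities
$E(V)$, $E(n)$ and $u$ have positive limits. The improved bounds hold
at $t_*$ by continuity, and Step~1 contradicts maximality. Therefore
$\lambda(t)\to0$, and
\begin{equation}\label{eq:lambda}
 \lambda(t)\asymp(t_*-t)^{2/3}.
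\end{equation}

\paragraph{Step 3. Rates and concentration.}
From now on $K$ is a fixed constant. By \eqref{eq:psiinf},
$|\psi(t,0)|\asymp\lambda^{-3/2}$, so $t_*$ is the maximal existence
time. Evaluating \eqref{eq:ric1} at the origin gives
$-V(t,0)=3g(t,0)+E(V)\asymp\lambda^{-2}$. Since $\eta$ is small, also
$-n(t,0)\asymp\lambda^{-2}$. The inequalities
\[
 \norm\psi_\infty\le C\norm{\nabla\psi}_2^{1/2}\norm{\Delta\psi}_2^{1/2},
 \qquad
 \norm n_\infty\le C\norm n_2^{1/4}\norm{\Delta n}_2^{3/4},
\]
together with \eqref{eq:B2}, now give
$\norm{\nabla\psi}_2\asymp\lambda^{-1}$ and
$\norm n_2\asymp\lambda^{-1/2}$. We have already seen that
$E(n)\asymp\lambda^{-2}$.

By \eqref{eq:adiabatic}, $\norm z_2$ has a limit at $t_*$. Mass
conservation then shows that $|a|^2$ has a limit $M_\infty$, with
$||a|^2-M_\infty|\le C\eps\lambda^{1/2}$.

In the original variables, $T=\lambda_0^{3/2}t_*$, and
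\eqref{eq:lambda} becomes $\lambda_0\lambda\asymp\ell$. In particular
$\eps\lambda^{1/2}\asymp(T-t)^{1/3}$. The preceding estimates give
(i), and \eqref{eq:B2} gives (ii). The remaining bounds in (iii) are
\eqref{eq:zsmall} and the tail estimate of Lemma~\ref{lem:gs}.
\end{proof}

\section{Perturbations of the self-similar solution}

We use two known results. By \cite{Masselin}, as collected in
\cite[Section~2.2]{Yin}, the first profile is a smooth radial solution
of \eqref{eq:profile} such that
\begin{equation}\label{eq:masselin}
 P>0,\qquad P'\le0,\qquad P(0)^2<\tfrac{44}9,\qquad
 |N^{(j)}(r)|\le C_j(1+r)^{-2-j}\quad(j\ge0).
\end{equation}
The function $P$ and its derivatives decay exponentially. Thus
$E(N)=1$ and $\phi(N)=P/\norm P_2$.

By \cite[Theorem~1.1]{Yin}, there is a radial solution $(\psi_*,n_*)$
of \eqref{eq:Z} on an interval $[0,T_*)$, with values in $\X$, and a
real phase $\gamma(t)$ with the following property. With
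$\ell_*=\sqrt3(T_*-t)^{2/3}$, for every $s$,
\begin{equation}\label{eq:yin}
 (T_*-t)\e^{-\ii\gamma}\psi_*(t,\ell_*\cdot)\to P,\qquad
 \ell_*^2n_*(t,\ell_*\cdot)\to N\qquad\text{in }H^s\text{ as }t\uparrow T_* .
\end{equation}

\begin{lemma}[The first profile lies in the cone]\label{lem:profile}
The functions $N$ and $(\Theta+2)N$ are nonzero cavities.
\end{lemma}

\begin{proof}
Take $V=N$ and $\rho=P^2$ in \eqref{eq:ric1}--\eqref{eq:D2}. Applying
$-D^{j-1}A_3$ to the second equation in \eqref{eq:profile} gives
\begin{equation}\label{eq:Nj}
 (\Theta+2j)(\Theta+2j+\tfrac32)N_j=\tfrac94D^j\rho,
 \qquad\text{hence}\qquad N_j=\tfrac94A_{2j}A_{2j+3/2}D^j\rho .
\end{equation}
For $j=2$ or $3$, the inequality $D^j\rho\ge2\rho N_j$ implies
$N_j\ge0$. Indeed, by \eqref{eq:Nj} the supremum $m$ of the negative
part of $N_j$ then satisfies
\[
 m\le\frac{9P(0)^2}{4j(2j+3/2)}\,m\le\frac9{44}P(0)^2\,m ,
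\]
and \eqref{eq:masselin} forces $m=0$.

For $j=2$ the required inequality follows from \eqref{eq:D2}. Thus
$N_2\ge0$ and $g>0$. By \eqref{eq:ric2}, $g'\le rg^2$. Integrating
$(r^5g)'\le5r^4g+r^6g^2$ and using Cauchy--Schwarz gives
$g\le\sqrt{5q}+r^2q$. Multiply by $g$ and use
$g\sqrt{5q}\le\frac12g^2+\frac52q$. We obtain $g^2\le5q+2r^2gq$. Since
$r^2Dq=5q-g^2$, this means that $D(\rho q)\ge0$.

Now \eqref{eq:D2} reads $D^2\rho=2\rho N_2+2(DP)^2+6\rho q$. Therefore
\[
 D^3\rho=2\rho N_3+4g\rho N_2+4\,DP\,D^2P+6D(\rho q)\ge2\rho N_3 .
\]
Hence $N_3\ge0$, and $N$ is a cavity. It is nonzero because $E(N)=1$.
Finally, by \eqref{eq:Nj} and \eqref{eq:pos},
\[
 \bigl((\Theta+2)N\bigr)_3=(\Theta+6)N_3=\tfrac94A_{15/2}D^3\rho>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:yin}]
By Lemma~\ref{lem:profile} and \eqref{eq:masselin},
Theorem~\ref{thm:main} applies to
\[
 U=N,\qquad W=2\cdot3^{-1/4}(\Theta+2)N,\qquad M=3^{3/2}\norm P_2^2 .
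\]
For $t_0<T_*$ take $\lambda_0=\ell_*(t_0)$, so that
$\lambda_0^{3/2}=3^{3/4}(T_*-t_0)$. After a constant phase rotation,
\eqref{eq:yin} shows that the first two terms of \eqref{eq:data} for
the state at time $t_0$ tend to zero as $t_0\uparrow T_*$.

For the third term, put $f=n_*-\ell_*^{-2}N(\cdot/\ell_*)$ and rescale
as in \eqref{eq:Zeps}. The interval $[t_0,(t_0+T_*)/2]$ becomes an
interval of fixed length. On it $f\to0$ uniformly in $H^{10}$ by
\eqref{eq:yin}. The wave equation and \eqref{eq:yin} with $s=12$ show
that $\ddot f$ stays bounded in $H^{10}$. Taylor's formula gives
$\dot f(t_0)\to0$ in $H^{10}$. The rescaled time derivative of
$\ell_*^{-2}N(\cdot/\ell_*)$ at $t_0$ is exactly $W$. Hence the third
term also tends to zero.

For every $t_0$ close to $T_*$, the rotated state at time $t_0$
therefore lies in the open set \eqref{eq:data}. By continuous
dependence on $[0,t_0]$, so does the rotated state of every solution
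whose datum is sufficiently close in $\X$. Theorem~\ref{thm:main}
gives (i) and (ii) on $[t_0,T)$, and $0<T-t_0\le C(T_*-t_0)$. Since
$t_0$ can be taken arbitrarily close to $T_*$, the last assertion
follows.
\end{proof}

\appendix
\section{Uniform estimates for the ground state}\label{app:gs}

\begin{proof}[Proof of Lemma~\ref{lem:gs}]
\paragraph{The gap.}
A potential $V\in\mathcal V_B$ satisfies $|V|+|\nabla V|\le CB$ and,
by the radial Sobolev inequality, $|V|\le CB/r$. Thus $\mathcal V_B$
is precompact in the space of continuous functions vanishing at
infinity. The first two min--max values of $-\Delta+V$ are
$1$-Lipschitz in the supremum norm. On the closure of $\mathcal V_B$
the first is at most $-1/B$, so it is a simple isolated eigenvalue.
The difference of the two values therefore has a positive minimum.
This bounds $S_V$.

\paragraph{Regularity and dependence on the potential.}
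The bounds for $\phi=\phi(V)$ in $H^8$ and $H^{12}$ follow by iterating
$\Delta\phi=(V+E)\phi$. With $\tilde\phi=\phi(\tilde V)$ and
$\tilde E=E(\tilde V)$,
\[
 (-\Delta+V+E)(\tilde\phi-\phi)=(V-\tilde V+E-\tilde E)\tilde\phi,
 \qquad |E-\tilde E|\le\norm{V-\tilde V}_\infty .
\]
The gap bounds the component of $\tilde\phi$ orthogonal to $\phi$ by
$C_B\norm{V-\tilde V}_\infty$. Both functions are positive and
normalized, so $\norm{\tilde\phi-\phi}_2$ is at most $\sqrt2$ times
the norm of this component. Iterating the displayed equation gives the
$H^8$ bound.

\paragraph{The tail.}
For $\theta=1-\chi(2x/L)$, the eigenvalue equation gives
\[
 \int|\nabla(\theta\phi)|^2+\int(V+E)\theta^2\phi^2
 =\int|\nabla\theta|^2\phi^2\le C/L^2 .
\]
If $L\ge CB^2$, then $V+E\ge1/(2B)$ on the support of $\theta$, and the
tail estimate follows. For smaller $L$ it follows from
$\norm\phi_2=1$.

\paragraph{Time derivatives.}
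The formulas for $\dot E$ and $\dot\phi$ are those of first-order
perturbation theory for a simple isolated eigenvalue. Let $\Pi$ be the
orthogonal projection onto $\phi$. Then
$S_V=(-\Delta+V+E+\Pi)^{-1}-\Pi$. Differentiate this identity and use
$|\dot E|+\norm{\dot\Pi}\le C_B\norm{\dot V}_\infty$ to obtain the
bound for $\dot S_V$.
\end{proof}

\end{document}
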